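\documentclass[12pt]{article}
\usepackage{amsfonts, amsmath, amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Av}{Av}
\begin{document}

\title{Periodic solutions of the cubic wave equation in arbitrary
three-dimensional domains, with random linear frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Constructions of small periodic solutions of nonlinear wave equations usually
depend on a separation property of the singular sites, which is known only in
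special geometries. In this paper we consider the cubic wave equation in an
arbitrary bounded domain of $\mathbb{R}^{3}$, or on an arbitrary closed
three-manifold, with the linear frequencies as external parameters. We perturb
them by independent Gaussian variables of arbitrarily small variance. Almost
surely, every oscillating normal mode then continues to a Cantor family of
periodic solutions, whose frequencies have density one at the bifurcation
point. The only geometric information that is used is an upper bound for the
heat kernel. The proof is a Nash-Moser iteration in which the separation of
singular sites is replaced by a fractional moment estimate in the
Hilbert-Schmidt norm.
\end{abstract}

\section*{Introduction}

Each normal mode of a bounded cavity is a periodic solution of the linear wave
equation. For a Hamiltonian system with finitely many degrees of freedom, the
Lyapunov center theorem says that a nonresonant mode survives a nonlinear
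perturbation. For a nonlinear wave equation the same question is a small
divisor problem. If $\mu_{k}$ are the eigenvalues of $-\Delta$ and $\omega$ is
the frequency of the solution, the divisors are $\mu_{k}-\omega^{2}j^{2}$,
$j\in\mathbb{Z}$. A pair $(j,k)$ with a small divisor is called a singular
site.

The problem has been solved in a number of special geometries. Craig and Wayne
\cite{CW} introduced the combination of a Lyapunov-Schmidt reduction with a
Nash-Moser iteration in one space dimension. Tori and boxes of any dimension
are treated in \cite{Bo95,GP,BB}, Zoll manifolds in \cite{BBP}, and compact Lie
groups and homogeneous spaces in \cite{BP,BCP}. Very recently Dong \cite{Do}
obtained forced solutions on the disk. All of these works use explicit
knowledge of the spectrum to show that the singular sites form well separated
clusters. Berti, Corsi and Procesi \cite{BCP} point out that on a general
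compact manifold the problem is open, even for periodic solutions. In general
geometries one has periodic solutions of the forced Kirchhoff equation
\cite{Ba}, whose nonlinearity is diagonal in the eigenfunctions, and stability
over long finite times for Klein-Gordon equations \cite{BBGI,SLD}.

A standard form of the problem is the one with external parameters, in which a
Fourier multiplier $\mathcal{M}$ moves the linear frequencies, see
\cite{Bo05,EK}. In this paper we solve it, in this form, for every
three-dimensional geometry. We consider
\begin{equation}
\partial_{t}^{2}u-\Delta u+\mathcal{M}u+u^{3}=0\quad\text{on }\mathbb{R}\times
M. \label{nlw}
\end{equation}
Let $\varphi_{k}$ be a real orthonormal basis with $-\Delta\varphi_{k}=\mu
_{k}\varphi_{k}$. Given $\delta>0$ and independent standard Gaussian variables
$\xi_{k}$, we set
\[
\mathcal{M}\varphi_{k}=\delta\sqrt{1+\mu_{k}}\,\xi_{k}\varphi_{k},\qquad
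x_{k}=\mu_{k}+\delta\sqrt{1+\mu_{k}}\,\xi_{k}.
\]
The linear frequencies are thus $\sqrt{x_{k}}=\sqrt{\mu_{k}}+\delta\xi
_{k}/2+o(1)$.

\begin{theorem}
\label{T1}Let $M$ be a bounded open subset of $\mathbb{R}^{3}$, with Dirichlet
conditions, or a closed Riemannian manifold of dimension three, and let
$\delta>0$. Almost surely the following holds for every $k$ with $x_{k}>0$.
There is a Borel set $\mathcal{C}\subset(0,\infty)$ with
\[
\lim_{b\rightarrow0}b^{-1}\left\vert \mathcal{C}\cap(0,b)\right\vert =1
\]
such that for $\beta\in\mathcal{C}$ equation \eqref{nlw} has a real solution
$u\in C^{\infty}(\mathbb{R};\mathrm{Dom}\,\Delta)$ of period $2\pi/\omega$,
where $\omega^{2}=x_{k}+\beta$. Uniformly on $\mathbb{R}\times M$,
\[
u(t,\cdot)=\left(  \frac{4\beta}{3\int\varphi_{k}^{4}}\right)  ^{1/2}
\varphi_{k}\cos\omega t+\mathcal{O}(\beta).
\]
\end{theorem}

There is no hypothesis on the boundary, the geodesic flow or the
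multiplicities of the eigenvalues. Theorem \ref{T2} below is more precise: it
is enough to perturb the bifurcating mode and a fixed set of modes of density
zero. We do not prove the statement without parameters, $\delta=0$, which
remains open. Note also that $\mathcal{M}$ has order one, so it is stronger
than the bounded multipliers that suffice on tori.

The multiplier does not separate the singular sites. By Weyl's law, an
interval of unit length near $R^{2}$ contains on average a number of
eigenvalues of order $R$, with or without $\mathcal{M}$. A typical harmonic
$j\sim R$ therefore carries that many singular sites, and they are coupled to
those of the neighboring harmonics. We show that the linearized operator
nevertheless transmits almost nothing across certain intervals of harmonics.
These intervals play the role of the barriers of Simon and Spencer \cite{SS}.

The argument rests on two facts, both of which are borderline in dimension
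three. First, the coupling between the singular sites of two different
harmonics has a Hilbert-Schmidt norm that stays bounded on average as
$R\rightarrow\infty$. Second, a harmonic involves about $R^{2}$ Gaussian
eigenvalues of standard deviation $R$, so that translating all of them by one
unit changes their joint law by a bounded amount. We may then argue as if each
harmonic had its own random energy, and use fractional moments as in Aizenman
and Molchanov \cite{AM}. The estimate that we need is a form of the weak
$L^{1}$ bound in Hilbert-Schmidt norm used in \cite{AENSS}, and we include a
proof of it. It loses no logarithm, which is essential in the borderline case.

In Section 1 we describe the linear operator. In Section 2 we set up the
iteration, and prove that it converges under two conditions on the linearized
operators. Section 3 contains the deterministic estimates of the inverse, under
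three hypotheses. In Section 4 we show that these hypotheses hold with high
probability. In Section 5 we estimate the measure of the excised frequencies,
which completes the proof.

\section{Linear frequencies}

Let $M$ be a space of finite measure, and let $A\geq0$ be a real self-adjoint
operator on $L^{2}(M)$ such that
\begin{equation}
\Vert e^{-tA}\Vert_{L^{2}\rightarrow L^{\infty}}\leq Ct^{-3/4},\qquad
0<t\leq1. \label{heat}
\end{equation}
This holds for $A=-\Delta$ on a closed three-manifold. It holds for the
Dirichlet Laplacian of any bounded open subset of $\mathbb{R}^{3}$, whose heat
kernel is dominated by the free one. A nonnegative mass may be added in both
cases.

By \eqref{heat}, $\tr e^{-2tA}\leq C^{2}|M|t^{-3/2}$. Thus $A$ has a real
orthonormal eigenbasis $\varphi_{k}$, with eigenvalues $\mu_{k}$. Setting
$\lambda_{k}=\sqrt{1+\mu_{k}}$, we have
\begin{equation}
\#\{k:\lambda_{k}\leq\lambda\}\lesssim\lambda^{3},\qquad\Vert f\Vert_{\infty
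}\lesssim\Vert(1+A)^{4/5}f\Vert. \label{weyl}
\end{equation}
The second inequality follows by integrating \eqref{heat} against
$t^{-1/5}e^{-t}$. These are the only properties of $A$ that are used.

The letter $R$ always denotes a large power of $8$, and $\ell=R^{1/50}$. By
\eqref{weyl} and the pigeonhole principle there is an interval $[y_{R}
-\ell,y_{R}+2\ell)\subset[R,2R]$ such that the set
\[
\cA_{R}=\{k:y_{R}-\ell\leq\lambda_{k}<y_{R}+2\ell\}
\]
satisfies
\begin{equation}
\#\cA_{R}\lesssim\ell R^{2}. \label{active}
\end{equation}
We call these the \emph{active} modes at scale $R$. Let $\cS_{0}$ be the union
of the sets $\cA_{R}$ and of the finite set $\{k:\mu_{k}=0\}$. Then
\[
\#\{k\in\cS_{0}:\lambda_{k}\leq\lambda\}\lesssim\lambda^{2+1/50}.
\]

Fix any set of modes $\cS\supset\cS_{0}$. Let $\xi_{k}$ be independent standard
Gaussian variables for $k\in\cS$, and put $\xi_{k}=0$ for $k\notin\cS$. Define
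\[
H\varphi_{k}=x_{k}\varphi_{k},\qquad x_{k}=\mu_{k}+\delta\lambda_{k}\xi_{k}.
\]
Fix also a mode $k_{0}\in\cS$, and let
\[
\zeta=\Big(\frac{4}{3\int\varphi_{k_{0}}^{4}}\Big)^{1/2}\varphi_{k_{0}}\cos
t,\qquad C_{1}=3\Vert\zeta\Vert_{\infty}^{2}+1.
\]
Choose an integer $j_{0}\geq3$ with $j_{0}^{2}\geq2C_{1}+2$. For $\nu>0$ let
$\Xi_{\nu}$ be the event that $x_{k_{0}}\geq\nu$ and
\begin{gather}
|\xi_{k}|\leq\nu^{-1}\log(2+\lambda_{k})\quad\text{for all }k,\label{xi}\\
|x_{k}-j^{2}x_{k_{0}}|\geq\nu\quad\text{for }0\leq j\leq j_{0},\ (j,k)\neq
(1,k_{0}). \label{nonres}
\end{gather}
By the Borel-Cantelli lemma, \eqref{xi} holds almost surely for some $\nu$, and
then $x_{k}\rightarrow\infty$. Each difference in \eqref{nonres} is almost
surely nonzero. Hence the events $\Xi_{1/n}$ exhaust $\{x_{k_{0}}>0\}$ up to a
null set.

We fix $\nu$. Constants may depend on $A$, $\delta$, $k_{0}$ and $\nu$, but not
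on $\xi\in\Xi_{\nu}$. For such $\xi$ we have $\Vert(1+A)f\Vert\asymp\Vert
Hf\Vert+\Vert f\Vert$.

\section{The Nash-Moser iteration}

We look for solutions of $\partial_{t}^{2}u+Hu+u^{3}=0$ of the form
$u(t)=\sqrt{\beta}\,v(\omega t)$, where $\omega^{2}=x_{k_{0}}+\beta$ and $v$
is even and $2\pi$-periodic. They are the zeros of
\[
F(v)=\beta^{-1}D(\beta)v+v^{3},\qquad D(\beta)=H+(x_{k_{0}}+\beta)\partial
_{t}^{2}.
\]

\begin{theorem}
\label{T2}Assume \eqref{heat}, and let $\delta>0$, $\cS\supset\cS_{0}$ and
$k_{0}\in\cS$. Almost surely on $\{x_{k_{0}}>0\}$ there is a Borel set
$\mathcal{C}\subset(0,\infty)$, of density one at $0$, with the following
property. For $\beta\in\mathcal{C}$ the map $F$ has a real even zero $v\in
C^{\infty}(\mathbb{T};\mathrm{Dom}\,A)$, and $\Vert v-\zeta\Vert_{\infty
}=\mathcal{O}(\beta^{1/2})$.
\end{theorem}

Theorem \ref{T1} is the case in which $\cS$ contains all the modes.

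We work in the space of even functions in $L^{2}(\mathbb{T};L^{2}(M))$, with
norm $\Vert\cdot\Vert$. Let $P_{j}$ be the projection on the harmonic $\cos
jt$, and write $\psi_{j}=P_{j}\psi$. The projections $P_{\leq y}$, $P_{>y}$ and
$P_{I}$ are the corresponding sums. A function has \emph{degree} $N$ if it is
in the range of $P_{\leq N}$. An operator $E$ has \emph{band} $r$ if
$P_{j}EP_{j^{\prime}}=0$ for $|j-j^{\prime}|>r$. For $v=\sum_{m\in\mathbb{Z}
}v_{m}e^{imt}$ we also use the norms
\[
\Vert v\Vert_{A}=\Vert(1+A)v\Vert,\qquad|v|=\sum_{m}(1+|m|)^{4}\Vert
v_{m}\Vert_{\infty}.
\]
The second is an algebra norm. If $v$ has degree $N$, then \eqref{weyl} gives
\begin{equation}
\Vert v\Vert_{\infty}\lesssim N^{1/2}\Vert(1+A)^{4/5}v\Vert,\qquad|v|\lesssim
N^{5}\Vert v\Vert_{A}. \label{bern}
\end{equation}

Throughout, $\xi\in\Xi_{\nu}$ and $\beta$ lies in or near $[b,2b]$, where $b$
is small enough in terms of the constants.

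\subsection*{Lyapunov-Schmidt approximation}

Let $\Pi$ be the orthogonal projection on $\zeta$. We have $D\zeta=-\beta\zeta$,
and the amplitude of $\zeta$ was chosen to solve the leading bifurcation
equation $\Pi\zeta^{3}=\zeta$. By \eqref{nonres}, $D$ has a bounded inverse on
the range of $(1-\Pi)P_{\leq j_{0}}$. We define
\[
v_{0}=\zeta-\beta D^{-1}(1-\Pi)\zeta^{3}.
\]
This function has degree $3$ and is holomorphic in $\beta$. Since
$F(v_{0})=v_{0}^{3}-\zeta^{3}$, we have
\begin{equation}
\Vert v_{0}-\zeta\Vert_{A}+\Vert F(v_{0})\Vert\lesssim b. \label{init}
\end{equation}

\subsection*{Scales and excisions}

Set $N_{0}=\lfloor b^{-1/100000}\rfloor$ and $N_{p+1}=N_{p}^{1000}$, so that
$N_{1}\asymp b^{-1/100}$. The intervals of \emph{generation} $p$ are obtained
by dividing $[b,2b]$ into $N_{p}^{20}$ equal parts. Such an interval $J$ has
center $\beta_{J}$, and $U_{J}$ is the complex disk of radius $2|J|$ around
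$\beta_{J}$.

All intervals of generation $0$ are retained. For each retained $J$ of
generation $p$ we shall have a function $v_{p}$ of degree $N_{p}$, holomorphic
on $U_{J}$ and real for real $\beta$, such that
\begin{equation}
\Vert F(v_{p})\Vert\leq N_{p+1}^{-61} \label{ind1}
\end{equation}
and, for $p\geq1$,
\begin{equation}
P_{\leq N_{p}}F(v_{p})=0,\qquad\Vert v_{p}-v_{p-1}\Vert_{A}\leq2N_{p}
^{10}\Vert F(v_{p-1})\Vert\leq N_{p}^{-50}. \label{ind2}
\end{equation}
For $p=0$, \eqref{ind1} follows from \eqref{init}. By \eqref{bern},
\eqref{init} and \eqref{ind2}, on $U_{J}$ we have
\begin{equation}
\Vert v_{p}-\zeta\Vert_{\infty}\lesssim b^{1/2},\qquad\Vert v_{p}\Vert
_{A}+|v_{p}|\lesssim1. \label{unif}
\end{equation}
For $|\beta-\beta_{J}|\leq|J|$ and $1\leq q\leq p$, the Cauchy estimates give
$b\Vert\partial_{\beta}(v_{q}-v_{q-1})\Vert_{\infty}\lesssim N_{q}^{-29}$.
Hence on this smaller disk
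\begin{equation}
\Vert\partial_{\beta}(3\beta v_{p}^{2})\Vert_{\infty}\leq C_{1}. \label{lip}
\end{equation}

Let $N=N_{p+1}$ and
\[
L(\beta)=P_{\leq N}\big(D(\beta)+3\beta v_{p}^{2}\big)P_{\leq N}.
\]
An interval $J^{\prime}\subset J$ of generation $p+1$ is retained if the
following conditions hold, where $\omega^{2}=x_{k_{0}}+\beta_{J^{\prime}}$.

\begin{description}
\item[(c1)] $\Vert L(\beta_{J^{\prime}})^{-1}\Vert\leq b^{-1}N^{7}$.

\item[(c2)] For every $R\in[N^{1/2},N^{3/4}]$ and every $\beta\in
U_{J^{\prime}}$,
\[
\Vert P_{>2R/\omega}\,\beta L(\beta)^{-1}P_{\leq R/\omega}\Vert\leq e^{-(\log
N)^{2}/5}.
\]
\end{description}

By \eqref{lip} we have
\begin{equation}
\Vert L(\beta)-L(\beta_{J^{\prime}})\Vert\lesssim bN^{-18}\quad\text{on
}U_{J^{\prime}}. \label{vary}
\end{equation}
Thus (c1) implies that $\mathcal{G}=\beta L(\beta)^{-1}$ exists on
$U_{J^{\prime}}$, with
\begin{equation}
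\Vert\mathcal{G}\Vert\lesssim N^{7},\qquad\Vert\mathcal{G}f\Vert_{A}\leq
N^{10}\Vert f\Vert. \label{G}
\end{equation}
The second bound follows from the first, since $\Vert(L-H)P_{\leq N}
\Vert\lesssim N^{2}$.

\subsection*{The inductive step}

\begin{proposition}
\label{Pstep}If $J^{\prime}$ is retained, there is a function $v_{p+1}$ on
$U_{J^{\prime}}$ with the above properties. Moreover $\Vert F(v_{p+1})\Vert\leq
e^{-(\log N)^{2}/10}$.
\end{proposition}

\begin{proof}
The equation $P_{\leq N}F(v_{p}+h)=0$ for $h$ of degree $N$ reads
\[
h=-\mathcal{G}g(h),\qquad g(h)=P_{\leq N}\big(F(v_{p})+3v_{p}h^{2}+h^{3}\big).
\]
By \eqref{bern}, \eqref{ind1} and \eqref{G}, the right side is a contraction of
the ball $\Vert h\Vert_{A}\leq N^{-50}$. The fixed point is holomorphic, it is
real for real $\beta$, and $v_{p+1}=v_{p}+h$ satisfies \eqref{ind2}.

Let $\tau(y)=\Vert P_{>y}h\Vert$, and take $y=R/\omega$ with $R$ as in (c2).
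The function $g(P_{\leq y/4}h)$ has degree $y$. Therefore $\Vert
P_{>y}g(h)\Vert\lesssim N^{-49}\tau(y/4)$. Since $\Vert g(h)\Vert\leq1$, we
obtain from (c2) and \eqref{G} that
\[
\tau(2y)\leq e^{-(\log N)^{2}/5}+N^{-1}\tau(y/4).
\]
Consecutive values of $y$ differ by a factor $8$, and there are at least $(\log
N)/9$ of them. Iterating, we find $\tau(N/4)\lesssim e^{-(\log N)^{2}/9}$.

Finally $F(v_{p+1})=P_{>N}v_{p+1}^{3}$, and this expression vanishes when $h$
is replaced by $P_{\leq N/4}h$. Hence $\Vert F(v_{p+1})\Vert\lesssim\tau(N/4)$.
This proves the stated bound, which implies \eqref{ind1}.
\end{proof}

Let $\mathcal{C}_{b}$ be the set of $\beta$ that are interior to a retained
interval of every generation. For $\beta\in\mathcal{C}_{b}$, the norms $\Vert
v_{p}-v_{p-1}\Vert_{A}$ decay faster than any power of $N_{p}$, by \eqref{ind2}
and Proposition \ref{Pstep}. Thus $v_{p}$ converges in $C^{\infty}
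(\mathbb{T};\mathrm{Dom}\,A)$ to a zero of $F$ that satisfies \eqref{unif}. It
remains to estimate the measure of $\mathcal{C}_{b}$. The difficulty is the
condition (c2).

\section{Estimates of the inverse}

In this section and the next we fix a large scale $R$, and a frequency $\omega$
in a compact subset of $(0,\infty)$. We use the notation
\[
r=\lfloor R^{1/200}\rfloor,\quad K=\lfloor R^{1/100}\rfloor,\quad
n_{0}=\lceil\log R\rceil+2,\quad\Theta=R^{11/10},\quad\eta=R^{-10}.
\]
Let
\[
I=\{j\in\mathbb{Z}:y_{R}\leq\omega j\leq y_{R}+\ell\},\qquad\Omega_{j}
=\omega^{2}j^{2}.
\]
We fix a real even function $a$ of degree $r$ with $|a|\leq1$, and define
\[
L_{I}=P_{I}(D+a)P_{I},\qquad D=H+\omega^{2}\partial_{t}^{2}.
\]
On the harmonic $j$ the operator $D$ acts as $D_{j}=H-\Omega_{j}$. For
$j,j^{\prime}\in I$, the block $P_{j}aP_{j^{\prime}}$ is multiplication by
$a_{j-j^{\prime}}$. The weight
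\[
W_{j}=(1+D_{j}^{2})^{-1/2},\qquad W=\bigoplus_{j\in I}W_{j},
\]
is concentrated on the singular sites. Its eigenvalues are denoted by
$W_{j}(k)$.

\begin{definition}
A \emph{cut} is an integer $c\in I$ at distance at least $10r$ from the ends of
$I$. It separates the harmonics $j\leq c$ from the harmonics $j>c$. The
distance to the cut is $d_{j}=c+1-j$ for $j\leq c$, and $d_{j}=j-c$ for $j>c$.
The \emph{coupling} across the cut is
\[
Z(c)=\sum_{\substack{j\leq c<j^{\prime}\\j^{\prime}-j\leq r}}(j^{\prime
}-j)^{-4}\Vert W_{j}\hat{a}_{j^{\prime}-j}W_{j^{\prime}}\Vert_{\HS}^{2},
\]
where $\hat{a}_{m}=a_{m}/\Vert a_{m}\Vert_{\infty}$, or $\hat{a}_{m}=0$ if
$a_{m}=0$. An operator $E$ is \emph{admissible} if it has band $r$ and $\Vert
E\Vert\leq R^{-4/3}$. It need not be self-adjoint.
\end{definition}

In Section 4 we choose an increasing list of $30n_{0}(K+1)+1$ cuts, with mutual
distances at least $10r$. Every $(K+1)$-th of them, starting with the first, is
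called a \emph{separator}. The $K$ cuts between two consecutive separators form
a \emph{group}. Every fifteenth separator, starting with the first, is denoted
by $z_{g}$, $-n_{0}\leq g\leq n_{0}$. The fifteen groups between $z_{g}$ and
$z_{g+1}$ form a \emph{block}. Our hypotheses are the following.

\begin{description}
\item[(h1)] $\Vert L_{I}^{-1}\Vert\leq\Theta$.

\item[(h2)] For each block, the sum of $Z(c)$ over its $15K$ cuts is at most
$C_{2}K$.

\item[(h3)] For each block and every admissible $E$ acting on the range of
$P_{I}$,
\[
\Vert P_{\leq z_{g}+r}(L_{I}+E)^{-1}P_{>z_{g+1}-r}\Vert\leq R^{-1}.
\]
\end{description}

The role of (h2), whose constant is fixed in Lemma \ref{Lh2}, is to make (h3)
very likely.

\begin{theorem}
\label{Tbar}Assume (h1) and (h3). Let $N\geq2R/\omega$, let $E$ be admissible,
and suppose that $L=P_{\leq N}(D+a+E)P_{\leq N}$ is invertible and $\Vert
a+E\Vert\leq1$. Then
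\[
\Vert P_{>2R/\omega}L^{-1}P_{\leq R/\omega}\Vert\leq\Vert a+E\Vert\,\Vert
L^{-1}\Vert^{2}R^{-\log R}.
\]
\end{theorem}

We first show that (h1) is stable under perturbations that are either small or
supported far from the singular sites.

\begin{lemma}
\label{Lpert}Assume (h1). Let $Q$ be the projection on a set of sites $(j,k)$,
$j\in I$, on which $|D|\gtrsim R$, and put $S=Q+R^{-2/3}$. If $\Vert U\Vert
\leq4$, then $G_{U}=(L_{I}+SUS)^{-1}$ exists, and
\[
\Vert G_{U}\Vert\leq2\Theta,\qquad\Vert SG_{U}S\Vert\lesssim R^{-7/30}.
\]
\end{lemma}

\begin{proof}
Suppose that $G=(D+V)^{-1}$, with $\Vert V\Vert\lesssim1$ and $\Vert G\Vert
\leq2\Theta$. The identities $QG=D^{-1}Q(1-VG)$ and $GQ=(1-GV)QD^{-1}$ give
\[
\Vert SG\Vert+\Vert GS\Vert\lesssim\Theta R^{-2/3},\qquad\Vert SGS\Vert
\lesssim\Theta R^{-4/3}=R^{-7/30}.
\]
We apply this to $G_{0}$. The Neumann series for $G_{U}$ converges, and $\Vert
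G_{U}-G_{0}\Vert\lesssim\Theta^{2}R^{-4/3}=o(\Theta)$. Now the same bounds
apply to $G_{U}$.
\end{proof}

\begin{proof}
[Proof of Theorem \ref{Tbar}]Let $V=a+E$ and $G=(P_{I}LP_{I})^{-1}$. By Lemma
\ref{Lpert} with $Q=0$, we have $\Vert G\Vert\leq2\Theta$. Let $\chi
_{g}=P_{\leq z_{g}}$, and let $\Sigma_{g}$ be the projection on the harmonics
in $(z_{g}-r,z_{g}+r]$. Then $[V,\chi_{g}]=\Sigma_{g}[V,\chi_{g}]\Sigma_{g}$,
and this commutator has norm at most $\Vert V\Vert$. By (h3) for $E$ and for
$E^{\ast}$, we have $\Vert\Sigma_{g}G\Sigma_{g\pm1}\Vert\leq R^{-1}$.

If $f$ is supported in $I\cap\{j>z_{n_{0}}\}$, then $\chi_{g+1}Gf=G[V,\chi
_{g+1}]Gf$ for $g<n_{0}$. Hence $\Vert\Sigma_{g}Gf\Vert\leq R^{-1}\Vert
\Sigma_{g+1}Gf\Vert$, and so
\[
\Vert\Sigma_{0}Gf\Vert\leq2\Theta R^{-n_{0}}\Vert f\Vert.
\]
By symmetry the same holds for $f$ supported in $I\cap\{j\leq z_{-n_{0}}\}$.

Now let $\psi=L^{-1}P_{\leq R/\omega}f$. Then $P_{I}\psi=-GP_{I}V(1-P_{I})\psi$,
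and the source here is supported within $r$ of the ends of $I$. Thus
$\Vert\Sigma_{0}\psi\Vert\leq4\Theta R^{-n_{0}}\Vert\psi\Vert\leq R^{-\log
R}\Vert\psi\Vert$. The theorem follows from $L(1-\chi_{0})\psi=-[V,\chi
_{0}]\psi$.
\end{proof}

The main estimate concerns a single group $c_{1}<\dots<c_{K}$, after scalar
energies have been added to the harmonics near its cuts. For the cut $c_{i}$
define two profiles on $I$,
\[
\gamma_{2i-1}(j)=d_{j}^{-1}\mathbf{1}_{(c_{i}-2r,\,c_{i}]}(j),\qquad
\gamma_{2i}(j)=d_{j}^{-1}\mathbf{1}_{(c_{i},\,c_{i}+2r]}(j).
\]
Their supports are disjoint, and we regard them as operators that are scalar on
each harmonic. The symbol $\Av$ denotes the average over independent variables
$t_{n}$, uniformly distributed in $[-1,1]$.

\begin{proposition}
\label{Pav}Let $\Psi:I\rightarrow[-1,1]$ vanish on the supports of the
$\gamma_{n}$, and let
\[
G(t)=\Big(L_{I}+\Psi+\sum_{n=1}^{2K}t_{n}\gamma_{n}-i\eta\Big)^{-1}.
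\]
There is an absolute constant $C$ such that
\[
\Av\Vert P_{\leq c_{1}}G(t)P_{>c_{K}}\Vert^{1/2}\leq C\eta^{-3/4}\Vert
W\Vert_{\HS}^{1/2}\prod_{i=1}^{K}C|a|^{1/2}(1+Z(c_{i}))^{1/4}.
\]
\end{proposition}

The proof uses two lemmas. We begin with a general remark. If $T$ is
self-adjoint, $\Gamma\geq\eta$ is bounded and $G=(T-i\Gamma)^{-1}$, then
\begin{equation}
\Vert G\Vert\leq\eta^{-1},\qquad\im G=G^{\ast}\Gamma G,\qquad\Vert\Gamma
^{1/2}G\Gamma^{1/2}\Vert\leq1. \label{diss}
\end{equation}
The last bound holds because $X=\Gamma^{1/2}G\Gamma^{1/2}$ satisfies $X^{\ast
}X=\im X$.

Let $G_{n}$ be $G(t)$ with $t_{1}=\dots=t_{n}=-i$ and the other variables real.
Its damping term is $\Gamma_{n}=\eta+\gamma_{1}+\dots+\gamma_{n}$. We put
\[
O_{n}=(\eta P_{\leq c_{1}}+\gamma_{1}+\dots+\gamma_{n})^{1/2},\qquad\sigma
_{n}=\gamma_{n}^{1/2}.
\]

\begin{lemma}
\label{Lcut}If $n=2i$ and $f$ is supported in $\{j>c_{i}\}$, then
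\[
\Vert O_{n-1}G_{n}f\Vert\leq|a|\,\Vert\sigma_{n}G_{n}f\Vert,\qquad\Vert
O_{n-1}G_{n}\sigma_{n}\Vert_{\HS}\leq25|a|\,Z(c_{i})^{1/2}.
\]
\end{lemma}

\begin{proof}
Write $c=c_{i}$, $O=O_{n-1}$, $\sigma=\sigma_{n}$ and $\chi=P_{\leq c}$. Note
that $O^{2}\leq\chi\Gamma_{n}$. For each $m\geq1$ there are $m$ pairs $j\leq
c<j^{\prime}$ with $j^{\prime}-j=m$, and they satisfy $(d_{j}d_{j^{\prime}
})^{1/2}\leq m$.

Let $\psi=G_{n}f$. We pair the equation for $\psi$ with $\chi\psi$ and take
imaginary parts. This gives
\[
\Vert O\psi\Vert^{2}\leq|\langle\chi\psi,a(1-\chi)\psi\rangle|\leq\sum_{j\leq
c<j^{\prime}}\Vert a_{j^{\prime}-j}\Vert_{\infty}\Vert\psi_{j}\Vert\Vert
\psi_{j^{\prime}}\Vert.
\]
In the nonzero terms $\Vert\psi_{j}\Vert\leq d_{j}^{1/2}\Vert O\psi\Vert$ and
$\Vert\psi_{j^{\prime}}\Vert\leq d_{j^{\prime}}^{1/2}\Vert\sigma\psi\Vert$. The
first inequality follows, as $\sum m^{2}\Vert a_{m}\Vert_{\infty}\leq|a|$.

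Next let $Y=G_{n}\sigma$. By \eqref{diss}, $\Vert P_{j}Y\Vert\leq d_{j}^{1/2}$
for $d_{j}\leq2r$, on both sides of the cut. For $d_{j}\leq r$ the equation for
$Y$ is
\[
D_{j}P_{j}Y=P_{j}\sigma+i\Gamma_{n}(j)P_{j}Y-\sum_{|m|\leq r}a_{m}P_{j-m}Y.
\]
Since $d_{j-m}\leq d_{j}(1+|m|)$, we obtain $\Vert W_{j}^{-1}P_{j}Y\Vert
\leq5d_{j}^{1/2}$. Let $G^{-}$ be the inverse of $\chi G_{n}^{-1}\chi$ on the
range of $\chi$. The same argument applied to $(G^{-})^{\ast}O$ gives $\Vert
OG^{-}P_{j}W_{j}^{-1}\Vert\leq5d_{j}^{1/2}$ for $c-r<j\leq c$.

Since $\chi\sigma=0$, we have $\chi Y=-G^{-}\chi a(1-\chi)Y$. Therefore
\[
OY=-\sum_{j\leq c<j^{\prime}}(OG^{-}P_{j}W_{j}^{-1})(W_{j}a_{j^{\prime}
-j}W_{j^{\prime}})(W_{j^{\prime}}^{-1}P_{j^{\prime}}Y).
\]
We estimate the middle factor in the Hilbert-Schmidt norm and the others in the
operator norm. By the Cauchy-Schwarz inequality,
\[
\Vert OY\Vert_{\HS}\leq25\Big(\sum_{m\geq1}m^{7}\Vert a_{m}\Vert_{\infty}
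^{2}\Big)^{1/2}Z(c)^{1/2}\leq25|a|\,Z(c)^{1/2}.
\]
\end{proof}

The next lemma is a variant of the Hilbert-Schmidt estimate of \cite{AENSS}.

\begin{lemma}
\label{Lkol}Let $\mathcal{F}(t_{n})=\sigma_{n}G_{n-1}\sigma_{n}$, with the
other variables fixed. If $B$ and $Y$ are Hilbert-Schmidt operators that do not
depend on $t_{n}$, then
\begin{align*}
\Av_{t_{n}}\Vert O_{n-1}G_{n-1}\sigma_{n}Y\Vert_{\HS}^{2}  &  \leq\pi\Vert
Y\Vert_{\HS}^{2},\\
\Av_{t_{n}}\Vert B\mathcal{F}Y\Vert_{\HS}^{1/2}  &  \leq C\Vert B\Vert
_{\HS}^{1/2}\Vert Y\Vert_{\HS}^{1/2}.
\end{align*}
\end{lemma}

\begin{proof}
By \eqref{diss}, $\mathcal{F}$ extends to a bounded holomorphic function on
$\im t_{n}<0$, with $\im\mathcal{F}\geq0$ and $\Vert\mathcal{F}(-i)\Vert\leq1$.
The uniform measure on $[-1,1]$ is at most $\pi$ times the Poisson measure of
the point $-i$. For a vector $y$ and real $t_{n}$ we have
\[
\Vert O_{n-1}G_{n-1}\sigma_{n}y\Vert^{2}\leq\im\langle y,\mathcal{F}y\rangle.
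\]
The Poisson formula, applied to the columns of $Y$, gives the first inequality.

The function $\phi=(-i\langle y,\mathcal{F}y\rangle)^{1/2}$ is bounded and
holomorphic, and $|\phi|\leq\sqrt{2}\,\mathrm{Re}\,\phi$. The Poisson formula
gives Kolmogorov's bound $\Av|\langle y,\mathcal{F}y\rangle|^{1/2}\lesssim\Vert
y\Vert$. By polarization and homogeneity,
\begin{equation}
\Av|\langle y^{\prime},\mathcal{F}y\rangle|^{1/2}\lesssim\Vert y^{\prime}
\Vert^{1/2}\Vert y\Vert^{1/2}. \label{kol}
\end{equation}
Let $\mathbf{g}$ and $\mathbf{g}^{\prime}$ be independent sequences of standard
complex Gaussian variables. If $X$ is Hilbert-Schmidt, then $\EE\Vert
X\mathbf{g}\Vert^{2}=\Vert X\Vert_{\HS}^{2}$ and $\EE\Vert X\mathbf{g}\Vert
^{4}\leq2\Vert X\Vert_{\HS}^{4}$. By H\"{o}lder's inequality,
\[
\Vert X\Vert_{\HS}^{1/2}\asymp\EE\Vert X\mathbf{g}\Vert^{1/2}\asymp
\EE|\langle\mathbf{g}^{\prime},X\mathbf{g}\rangle|^{1/2}.
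\]
We take $X=B\mathcal{F}Y$, and apply \eqref{kol} with $y=Y\mathbf{g}$ and
$y^{\prime}=B^{\ast}\mathbf{g}^{\prime}$.
\end{proof}

\begin{proof}
[Proof of Proposition \ref{Pav}]Let $P=P_{>c_{K}}$ and $q_{n}=\Vert O_{n}
G_{n}P\Vert_{\HS}$. The operator $Y=\sigma_{n}G_{n}P$ does not depend on
$t_{n}$, and $\Vert Y\Vert_{\HS}\leq q_{n}$. By the resolvent identity,
\begin{equation}
O_{n-1}G_{n-1}P=O_{n-1}G_{n}P-(t_{n}+i)\,O_{n-1}G_{n-1}\sigma_{n}Y.
\label{res}
\end{equation}
For odd $n$ we use the first inequality of Lemma \ref{Lkol}, and obtain
\[
\Av_{t_{n}}q_{n-1}^{1/2}\leq Cq_{n}^{1/2}.
\]

Let $n=2i$. By Lemma \ref{Lcut}, the first term on the right of \eqref{res} has
Hilbert-Schmidt norm at most $|a|\Vert Y\Vert_{\HS}$. In the second term we
write
\[
O_{n-1}G_{n-1}\sigma_{n}=B\big(1-(t_{n}+i)\mathcal{F}\big),\qquad
B=O_{n-1}G_{n}\sigma_{n}.
\]
The second inequalities of Lemmas \ref{Lcut} and \ref{Lkol} now give
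\[
\Av_{t_{n}}q_{n-1}^{1/2}\leq C|a|^{1/2}(1+Z(c_{i}))^{1/4}q_{n}^{1/2}.
\]
We average over $t_{1},t_{2},\dots$ in this order. At one end, $q_{0}\geq
\eta^{1/2}\Vert P_{\leq c_{1}}G(t)P\Vert$. At the other, $q_{2K}\lesssim\Vert
W\Vert_{\HS}\Vert W^{-1}G_{2K}\Vert\lesssim\eta^{-1}\Vert W\Vert_{\HS}$.
\end{proof}

\section{Verification of the hypotheses}

In this section the variables $\xi_{k}$ with $k\notin\cA_{R}$ are fixed and
satisfy \eqref{xi}. Probabilities refer to the active variables, and neither
$a$ nor $\omega$ depends on them.

\begin{theorem}
\label{Tprob}There is $\varepsilon_{0}>0$ such that, if $|a|\leq\varepsilon
_{0}$ and $R$ is large, then for a suitable list of cuts the hypotheses
(h1)--(h3) hold with probability at least $1-R^{-1/200}$.
\end{theorem}

The theorem is the sum of Lemmas \ref{Lh1}, \ref{Lh2} and \ref{Lh3} below. We
first collect some elementary bounds and choose the cuts.

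Let $j\in I$ and $k\notin\cA_{R}$. Then $|\lambda_{k}-\omega j|\geq\ell$, and
\eqref{xi} gives $|x_{k}-\Omega_{j}|\geq\frac{1}{2}|\lambda_{k}^{2}-\Omega
_{j}|$. By \eqref{weyl},
\begin{equation}
|x_{k}-\Omega_{j}|\gtrsim R\ell,\qquad\sum_{k\notin\cA_{R}}W_{j}(k)^{2}
\lesssim R. \label{inact}
\end{equation}
In particular $\Vert W\Vert_{\HS}\leq R^{2}$ for all values of the active
variables.

For $k\in\cA_{R}$, the variable $x_{k}$ has a Gaussian density $g_{k}$ with
standard deviation $\delta\lambda_{k}\asymp R$. Consecutive numbers $\Omega
_{j}$ differ by at least $2w$, where $w=\omega R$. Thus $\sum_{j}g_{k}
(y+\Omega_{j})\lesssim R^{-1}$ for all $y$, and so
\begin{equation}
\sum_{j\in I}\EE W_{j}(k)^{2}\lesssim R^{-1}. \label{EW}
\end{equation}
By \eqref{inact} this also holds for $k\notin\cA_{R}$. Define
\[
\rho_{j}=1+\frac{1}{R}\sum_{k\in\cA_{R}}\EE W_{j}(k)^{2}+\frac{1}{R^{2}}
\sum_{k\in\cA_{R}}\EE\big[e^{|\xi_{k}|}\mathbf{1}_{\{|x_{k}-\Omega_{j}
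|<w\}}\big].
\]
Then $\EE\Vert W_{j}\Vert_{\HS}^{2}\lesssim R\rho_{j}$, and $\sum_{j\in I}
\rho_{j}\lesssim\ell$ by \eqref{active} and \eqref{EW}. Since $\#I\asymp\ell$,
Markov's inequality shows that at least half of all cuts satisfy
\begin{equation}
\sum_{j\in I}\rho_{j}d_{j}^{-2}\leq C. \label{good}
\end{equation}
Among these one finds $\gtrsim\ell/r\geq R^{3/200}$ cuts with mutual distances
at least $10r$. This is more than $30n_{0}(K+1)+1$, and we take our list from
them. The list does not depend on the active variables.

\subsection{(h1) Wegner estimate}

\begin{lemma}
\label{Lh1}The probability that (h1) fails is $\mathcal{O}(R^{-3/50})$.
\end{lemma}

\begin{proof}
We follow Wegner's argument \cite{We}. Let $\Pi_{k}$ be the projection on the
sites $(j,k)$, $j\in I$, and let $\Lambda=[-1/\Theta,1/\Theta]$. By
\eqref{inact}, a unit eigenvector of $L_{I}$ with eigenvalue in $\Lambda$ has
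norm $\mathcal{O}(1/R)$ on the inactive modes. Thus the failure of (h1) implies
\[
\sum_{k\in\cA_{R}}\tr\big(\Pi_{k}\mathbf{1}_{\Lambda}(L_{I})\big)\geq1/2.
\]
We have $L_{I}=T+x_{k}\Pi_{k}$, where $T$ does not depend on $x_{k}$. The
spectral averaging inequality \cite{CH} states that $\int\langle f,\mathbf{1}
_{\Lambda}(T+x\Pi_{k})f\rangle\,dx\leq|\Lambda|$ for a unit vector $f$ in the
range of $\Pi_{k}$. Since $g_{k}\lesssim1/R$, the expectation of the above sum
is at most
\[
C\,\#\cA_{R}\cdot\#I\cdot(R\Theta)^{-1}\lesssim\ell^{2}R^{-1/10}=R^{-3/50}.
\]
\end{proof}

\subsection{(h2) Coupling of neighboring harmonics}

\begin{lemma}
\label{Lh2}For a suitable constant $C_{2}$, independent of $a$, the probability
that (h2) fails is $\mathcal{O}(n_{0}/K)$.
\end{lemma}

\begin{proof}
The matrix $\hat{a}_{m}(k,l)=\langle\varphi_{k},\hat{a}_{m}\varphi_{l}\rangle$
is a contraction, so its rows and columns have $\ell^{2}$ norm at most one. For
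$j\neq j^{\prime}$ consider
\[
\Vert W_{j}\hat{a}_{m}W_{j^{\prime}}\Vert_{\HS}^{2}=\sum_{k,l}|\hat{a}
_{m}(k,l)|^{2}W_{j}(k)^{2}W_{j^{\prime}}(l)^{2}.
\]
By independence and \eqref{EW}, the terms with $k\neq l$ have total expectation
$\lesssim R^{-1}\EE\Vert W_{j}\Vert_{\HS}^{2}\lesssim\rho_{j}$. If $k=l$, one
of the two weights is $\mathcal{O}(1/R)$, because $|\Omega_{j}-\Omega
_{j^{\prime}}|\geq2w$. Hence the whole expectation is $\lesssim\rho_{j}
+\rho_{j^{\prime}}$. By \eqref{good},
\[
\EE Z(c)\lesssim\sum_{j}\rho_{j}d_{j}^{-3}\lesssim1.
\]

Let $Z$ be the sum of $Z(c)$ over a block, so that $\EE Z\lesssim K$. Expand it
as above, and let $Z^{(k)}$ be the sum of the terms in which the mode $k$
occurs. A pair $(j,j^{\prime})$ appears for at most one cut, and $\sum_{j}
W_{j}(k)^{2}\lesssim1$ for every value of $x_{k}$. Thus $0\leq Z^{(k)}
\lesssim1$ and $\sum_{k}Z^{(k)}\leq2Z$.

The Efron-Stein inequality \cite[Theorem 3.1]{BLM} bounds the variance of $Z$
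by $\sum_{k}\EE(Z-Z_{k})^{2}$, for any functions $Z_{k}$ that do not depend on
$x_{k}$. With $Z_{k}=Z-Z^{(k)}$ we get
\[
\mathrm{Var}\,Z\leq\sum_{k}\EE(Z^{(k)})^{2}\lesssim\EE Z\lesssim K.
\]
By Chebyshev's inequality $\PP(Z>\EE Z+K)\lesssim1/K$. There are $2n_{0}$
blocks.
\end{proof}

\subsection{(h3) Decay across a block}

The energies $t_{n}$ of Proposition \ref{Pav} are not parameters of the
equation. We produce them by a change of variables of controlled cost, a device
familiar from proofs of the Mermin-Wagner theorem such as \cite{Pf}.

\begin{lemma}
\label{Lh3}If $\varepsilon_{0}$ is small enough, the probability that (h1) and
(h2) hold while (h3) fails is at most $R^{C}2^{-K}$.
\end{lemma}

\begin{proof}
Fix a block. Let $\mathcal{B}$ be the set of $x=(x_{k})_{k\in\cA_{R}}$ for which
(h1) and (h2) hold, and (h3) fails for this block. It is relatively open in a
closed set, hence Borel. Attach a variable $t_{n}\in[-1,1]$ to each of the
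$30K$ profiles of the block, and let $\Phi_{t}=\sum t_{n}\gamma_{n}$.

\emph{Step 1: change of variables.} Let $\theta\in C_{0}^{\infty}(-1,1)$ with
$0\leq\theta\leq1$ and $\theta=1$ on $[-1/2,1/2]$. The map
\[
T_{t}(y)=y+\sum_{j\in I}\Phi_{t}(j)\,\theta\Big(\frac{y-\Omega_{j}}{w}\Big)
\]
is a diffeomorphism of $\mathbb{R}$ that moves points by at most one. We let it
act on each active coordinate. By \eqref{inact} it fixes the inactive ones.
Then
\[
\PP(\mathcal{B})=\EE\Big[\mathbf{1}_{\mathcal{B}}(T_{t}x)\prod_{k\in\cA_{R}
}\mathcal{J}_{k}\Big],\qquad\mathcal{J}_{k}=\frac{g_{k}(T_{t}x_{k}
)T_{t}^{\prime}(x_{k})}{g_{k}(x_{k})},\qquad\EE\mathcal{J}_{k}=1.
\]
If $|x_{k}-\Omega_{j}|<w$, then $|\log\mathcal{J}_{k}|\lesssim(1+|\xi
_{k}|)|\Phi_{t}(j)|/R$, and hence $(\mathcal{J}_{k}-1)^{2}\lesssim
e^{|\xi_{k}|}\Phi_{t}(j)^{2}/R^{2}$. If there is no such $j$, then
$\mathcal{J}_{k}=1$. By independence and \eqref{good},
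\[
\EE\prod_{k}\mathcal{J}_{k}^{2}=\prod_{k}\big(1+\EE(\mathcal{J}_{k}
-1)^{2}\big)\leq\exp\Big(C\sum_{j}\rho_{j}\Phi_{t}(j)^{2}\Big)\leq e^{C_{3}K}.
\]
We apply the Cauchy-Schwarz inequality and average over $t$. The result is
\begin{equation}
\PP(\mathcal{B})^{2}\leq e^{C_{3}K}\sup_{x}\Av\mathbf{1}_{\mathcal{B}}
(T_{t}x). \label{cs}
\end{equation}

\emph{Step 2: comparison with scalar energies.} Let
\[
\widetilde{G}=(L_{I}(x)+\Phi_{t}-i\eta)^{-1}.
\]
We claim that if $y=T_{t}x\in\mathcal{B}$, then one of the fifteen groups
$c_{1}<\dots<c_{K}$ of the block satisfies
\begin{equation}
\Vert P_{\leq c_{1}}\widetilde{G}P_{>c_{K}}\Vert>R^{-10}. \label{leak}
\end{equation}
Suppose that none does. We have $L_{I}(y)=L_{I}(x)+\Phi_{t}+\mathcal{E}$, where
$\mathcal{E}$ is diagonal with entries $y_{k}-x_{k}-\Phi_{t}(j)$. These entries
are bounded by $2$, and they vanish if $|x_{k}-\Omega_{j}|\leq w/2$. Let $Q$ be
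the projection on the remaining sites. On them $|y_{k}-\Omega_{j}|\gtrsim R$,
so Lemma \ref{Lpert} applies to $L_{I}(y)$ with this $Q$.

Let $E$ be admissible, $G=(L_{I}(y)+E)^{-1}$ and $V=\mathcal{E}+i\eta+E$. Each
of $E$, $\mathcal{E}+i\eta$ and $V$ has the form $SUS$ with $\Vert U\Vert\leq4$.
Hence
\[
\Vert G\Vert,\ \Vert\widetilde{G}\Vert\leq2\Theta,\qquad\Vert S\widetilde
{G}S\Vert\lesssim R^{-7/30},\qquad G=\widetilde{G}-\widetilde{G}VG.
\]
Let $s_{0}=z_{g}+r$ and $s_{15}=z_{g+1}-r$, and let $s_{1},\dots,s_{14}$ be the
separators between them. Put $\chi_{i}=P_{\leq s_{i}}$ and $X_{i}=\chi
_{i}G(1-\chi_{15})$. For $1\leq i\leq15$,
\[
X_{i-1}=\chi_{i-1}\widetilde{G}(1-\chi_{15})-\chi_{i-1}\widetilde{G}
V(1-\chi_{i})G(1-\chi_{15})-\chi_{i-1}\widetilde{G}VX_{i}.
\]
Since $V$ has band $r$, in the first two terms $\widetilde{G}$ crosses the whole
$i$-th group. Since $S$ commutes with $\chi_{i-1}$, we obtain
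\[
\Vert SX_{i-1}\Vert\lesssim\Theta R^{-10}+R^{-7/30}\Vert SX_{i}\Vert.
\]
After fifteen steps, $\Vert X_{0}\Vert\leq R^{2/3}\Vert SX_{0}\Vert\lesssim
R^{2/3}\Theta R^{-7/2}=o(R^{-1})$. This holds uniformly in $E$, which
contradicts $y\in\mathcal{B}$. The claim is proved.

\emph{Step 3: averaging.} Fix $x$ such that $T_{t}x\in\mathcal{B}$ for some $t$.
The map $T_{t}$ changes each weight $W_{j}(k)$ by a factor of at most $2$. Thus,
by (h2), the sum of $Z(c)$ over the block is at most $16C_{2}K$ at the point
$x$. We apply Proposition \ref{Pav} to each group, taking for $\Psi$ the part
of $\Phi_{t}$ that belongs to the other groups. By the inequality of arithmetic
and geometric means and Markov's inequality, \eqref{leak} has probability at
most $R^{C}(C_{4}|a|^{1/2})^{K}$ with respect to $t$. By \eqref{cs} and Step 2,
\[
\PP(\mathcal{B})^{2}\leq15R^{C}\big(C_{4}e^{C_{3}}\varepsilon_{0}
^{1/2}\big)^{K}.
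\]
The constants $C_{3}$ and $C_{4}$ do not depend on $a$ or $R$. We choose
$\varepsilon_{0}$ so that $C_{4}e^{C_{3}}\varepsilon_{0}^{1/2}\leq1/4$, and sum
over the blocks.
\end{proof}

\section{Measure of the Cantor set}

We return to the iteration of Section 2. Let $J$ be a retained interval of
generation $p$, and let $N=N_{p+1}$.

\subsection{Variation of the eigenvalues}

Condition (c1) is treated by the monotonicity of the small eigenvalues in the
frequency, as in \cite{CW,BB}.

\begin{lemma}
\label{Lc1}For every $\xi\in\Xi_{\nu}$, the intervals of generation $p+1$ that
are excised by (c1) have total length $\mathcal{O}(bN^{-2})$.
\end{lemma}

\begin{proof}
For $\beta\in J$, the operators $L(\beta)$ form an analytic self-adjoint family,
bounded below and with compact resolvent. Let $\psi$ be a unit eigenvector with
eigenvalue $|\epsilon|\leq2bN^{-7}$. Since $\Vert D\psi\Vert\lesssim b$,
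\eqref{nonres} gives
\[
\Vert(1-\Pi)P_{\leq j_{0}}\psi\Vert\lesssim b.
\]
By \eqref{unif} and $\Pi\zeta^{3}=\zeta$,
\[
L\zeta=\beta\big(2\zeta+3(1-\Pi)\zeta^{3}+\mathcal{O}(b^{1/2})\big).
\]
Pairing with $\psi$, we find $\langle\psi,\zeta\rangle=\mathcal{O}(b^{1/2})$.
Hence $\Vert P_{>j_{0}}\psi\Vert^{2}\geq1/2$, and \eqref{lip} gives
\[
\langle\psi,\partial_{\beta}L\,\psi\rangle\leq-j_{0}^{2}/2+C_{1}\leq-1.
\]
Each ordered eigenvalue therefore decreases with speed at least one while it is
in $[-2bN^{-7},2bN^{-7}]$. It stays there for a set of $\beta\in J$ of length
at most $4bN^{-7}$. By \eqref{weyl} and the min-max principle, only
$\mathcal{O}(N^{4})$ ordered eigenvalues enter this window.

If $J^{\prime}$ fails (c1), then by \eqref{vary} some eigenvalue is in the
window for all $\beta\in J^{\prime}$. There are at most $N_{p}^{20}\leq N$
intervals $J$, so the excised length is $\mathcal{O}(bN^{-7+4+1})$.
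\end{proof}

\subsection{Dependence on the active modes}

In Theorem \ref{Tprob} the potential $a$ does not depend on the active
variables, whereas $v_{p}$ does. The next lemma shows that the dependence is an
admissible perturbation.

\begin{lemma}
\label{Lstab}Let $R\in[N^{1/2},N^{3/4}]$. Suppose that $\xi,\xi^{\circ}\in
\Xi_{\nu}$ agree outside $\cA_{R}$, and that $J$ is retained for both. Then
$\Vert v_{p}-v_{p}^{\circ}\Vert_{\infty}\leq R^{-4/3}$ for $\beta\in J$.
\end{lemma}

\begin{proof}
Since $b$ is small, $k_{0}\notin\cA_{R}$, and the frequency is the same for
$\xi$ and $\xi^{\circ}$. We prove the bound for $v_{q}-v_{q}^{\circ}$ by
induction on $q\leq p$. Note that $N_{p}\leq R^{1/500}$, so $D\gtrsim R^{2}$ on
the sites with $j\leq N_{p}$ and $k\in\cA_{R}$. The function
\[
f_{1}=D^{-1}(H^{\circ}-H)v_{q}^{\circ}
\]
is supported on these sites. We have $\Vert H^{\circ}-H\Vert\lesssim R\log R$,
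and by \eqref{unif} the active part of $v_{q}^{\circ}$ has norm $\mathcal{O}
(R^{-2})$. Hence $\Vert f_{1}\Vert\lesssim R^{-3}\log R$.

Write $v_{q}-v_{q}^{\circ}=f_{1}+f_{2}$. For $q=0$ the definition of $v_{0}$
gives $f_{2}=0$. For $q\geq1$ we subtract the two equations in \eqref{ind2},
and obtain
\[
(\beta^{-1}D+P_{\leq N_{q}}V)f_{2}=-P_{\leq N_{q}}Vf_{1},\qquad V=v_{q}
^{2}+v_{q}v_{q}^{\circ}+(v_{q}^{\circ})^{2}.
\]
By \eqref{ind2} and the induction hypothesis, $\Vert V-3v_{q-1}^{2}
\Vert_{\infty}\lesssim N_{q}^{-49}$. The operator on the left is thus a small
perturbation of the one that was inverted in \eqref{G} to construct $v_{q}$.
Hence $\Vert f_{2}\Vert_{A}\lesssim N_{q}^{10}\Vert f_{1}\Vert$. By
\eqref{bern},
\[
\Vert v_{q}-v_{q}^{\circ}\Vert_{\infty}\lesssim N_{p}^{1/2}\big(R^{8/5}
+N_{p}^{10}\big)R^{-3}\log R=o(R^{-4/3}).
\]
\end{proof}

\subsection{Density of good frequencies}

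\begin{proposition}
\label{Pc2}Fix an interval $J^{\prime}$ of generation $p+1$, contained in the
interval $J$ of generation $p$. Consider the event that $\xi\in\Xi_{\nu}$, that
$J$ is retained, and that $J^{\prime}$ satisfies (c1) but not (c2). Its
probability is $\mathcal{O}(N^{-1/400})$.
\end{proposition}

\begin{proof}
All the objects in the iteration are Borel functions of $\xi$. Fix $R\in
[N^{1/2},N^{3/4}]$, and condition on the variables outside $\cA_{R}$. This
fixes $\omega^{2}=x_{k_{0}}+\beta_{J^{\prime}}$. Let $\mathcal{Y}$ be the set of
values of the active variables for which $\xi\in\Xi_{\nu}$ and $J$ is retained.
We may assume that it is not empty. Choose one point $\xi^{\circ}\in
\mathcal{Y}$, and set
\[
a=3\beta_{J^{\prime}}\,v_{p}^{\circ}(\beta_{J^{\prime}})^{2}.
\]
This function does not depend on the active variables. It has degree
$2N_{p}\leq r$, and $|a|\lesssim b$ by \eqref{unif}. Thus Theorem \ref{Tprob}
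applies to it.

For $\xi\in\mathcal{Y}$ and $\beta\in U_{J^{\prime}}$ we have
\[
L(\beta)=P_{\leq N}\big(D(\beta_{J^{\prime}})+a+E\big)P_{\leq N},
\]
where $E$ has band $2N_{p}$. By \eqref{vary} and Lemma \ref{Lstab}, $\Vert
E\Vert\lesssim bR^{-4/3}$. So $E$ is admissible and $\Vert a+E\Vert\lesssim b$.
If (c1), (h1) and (h3) hold, then Theorem \ref{Tbar} and \eqref{G} give
\[
\Vert P_{>2R/\omega}\,\beta L(\beta)^{-1}P_{\leq R/\omega}\Vert\lesssim
N^{14}R^{-\log R}\leq N^{14}e^{-(\log N)^{2}/4}.
\]
This implies the inequality in (c2). Hence the conditional probability of a
failure at scale $R$ is at most $R^{-1/200}$. It remains to sum over $R$.
\end{proof}

\begin{proof}
[Proof of Theorem \ref{T2}]Let $b=2^{-i}$ with $i$ large. By Lemma \ref{Lc1},
the proportion of $[b,2b]$ excised by (c1) in all generations is
$\mathcal{O}(N_{1}^{-2})$. Let $m_{i}(\xi)$ be the further proportion excised
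by (c2). By Proposition \ref{Pc2},
\[
\EE\big[\mathbf{1}_{\Xi_{\nu}}m_{i}\big]\lesssim\sum_{p\geq1}N_{p}
^{-1/400}\lesssim2^{-i/40000}.
\]
This is summable in $i$, so $m_{i}\rightarrow0$ almost surely on $\Xi_{\nu}$.
Therefore $b^{-1}|\mathcal{C}_{b}|\rightarrow1$, and the set $\mathcal{C}
=\bigcup_{i}\mathcal{C}_{2^{-i}}$ has density one at $0$. The solutions for
$\beta\in\mathcal{C}$ were obtained at the end of Section 2. Finally we take
the union over $\nu=1/n$.
\end{proof}

\end{document}
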